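# Intersection cohomology and the Dao–Kurano vanishing conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dao and Kurano conjectured that cycles of dimension at most $d/2$ on a $d$-dimensional isolated singularity are numerically trivial. We prove this for all local domains containing a field, with arbitrary singularities. In mixed characteristic we prove it in dimensions below $d/2$, and in dimension $d/2$ for complete intersections. The remaining case follows from the weight-monodromy conjecture. We also prove, unconditionally and in every characteristic, their conjecture on isolated complete intersection singularities and their four vanishing and duality conjectures on Hochster's theta pairing. These include Dao's conjecture that $\theta=0$ in even dimension.

## 1. Introduction

Rings are Noetherian and modules are finitely generated. A *test complex* over a local ring $R$ is a bounded complex $F$ of finite free modules with homology of finite length. Put
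$$\chi_F(N)=\sum_i(-1)^i\operatorname{len}H_i(F\otimes_RN).$$

Suppose $R$ is a quotient of a regular local ring, as we assume whenever its Chow groups appear. Let $A_i(R)$ be the Chow group of $i$-cycles with rational coefficients. The local Riemann–Roch formula [F, §18.3, §20.1] reads
$$\chi_F(N)=\sum_i \operatorname{ch}_i(F)(\tau_i(N)).\tag{1.1}$$
Here $\operatorname{ch}_i(F):A_i(R)\to\mathbb Q$ is the local Chern character. The isomorphism $\tau:G_0(R)_{\mathbb Q}\to A_*(R)$ maps the span of the modules of dimension at most $t$ onto $\bigoplus_{i\le t}A_i(R)$.

Following Kurano [K2], a cycle is *numerically trivial* if it is killed by the local Chern character of every test complex. Write $\overline A_i(R)$ for $A_i(R)$ modulo such cycles. For $i<\dim R$, these groups measure the failure of Serre's vanishing theorem over singular rings, discovered by Dutta, Hochster and McLaughlin [DHM].

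**Conjecture 1** [DK, Conjecture 3.2]. Let $R$ be a local domain of dimension $d\ge1$ with an isolated singularity.

1. If $R$ is a complete intersection, then $\overline A_i(R)=0$ unless $i=d$ or $i=(d+1)/2$.
2. $\overline A_i(R)=0$ for $i\le d/2$.

For a local hypersurface with an isolated singularity, Hochster [H] defined
$$\theta(M,N)=\operatorname{len}\operatorname{Tor}_{2a+2}(M,N)-\operatorname{len}\operatorname{Tor}_{2a+1}(M,N),\qquad a\gg0.$$

**Conjecture 2** [DK, Conjecture 3.1(1)–(4)]. Over such a hypersurface of dimension $d$:

1. $\theta=0$ if $d$ is even (Dao's conjecture).
2. $\theta(M,N)=0$ if $\dim M+\dim N\le d$.
3. $\theta(M,N)=0$ if $\dim M\le d/2$.
4. If $d$ is odd and $M,N$ are maximal Cohen–Macaulay, then $\theta(M^*,N)=(-1)^{(d-1)/2}\theta(M,N)$.

### Previous results

Conjecture 1(1) was proved for cones over smooth projective varieties [DK, Proposition 3.3]. Conjecture 1(2) was known for $i\le1$ (see [R], [K2]). For cones, Kurano deduced it from Grothendieck's standard conjectures [K2, Remark 7.12]; see also [CK, §1].

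Conjecture 2(1) was proved in the graded case by Moore, Piepmeyer, Spiroff and Walker [MPSW]. It was proved in characteristic zero by Buchweitz–van Straten [BvS] and Polishchuk–Vaintrob [PV], and in characteristic $p$ under additional hypotheses by Walker [W]. Part (2) is a theorem of Brown, Miller, Thompson and Walker [BMTW]. Parts (3) and (4) were proved for complex hypersurfaces by Brown and Walker [BW]. I know of no earlier proof of (1), (3) or (4) in mixed characteristic in general dimension.

### New results

For a prime $p$, consider the following consequence of Deligne's weight-monodromy conjecture, for one fixed prime $\ell\neq p$.

> $(\mathrm W_n)$ If $Z$ is smooth and projective of dimension $n$ over a finite extension $K$ of $\mathbb Q_p$, the inertia invariants of $H^n(Z_{\bar K},\overline{\mathbb Q}_\ell)$ have Frobenius weights at most $n$.

**Theorem A.** Let $R$ be a local ring of residue characteristic $p\geq 0$. Suppose the smallest dimension $e$ of an irreducible component of $\operatorname{Spec}\widehat R$ is positive. Let $N$ be a module of dimension $t$. Then $\chi_F(N)=0$ for every test complex $F$ in each of the following cases:

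- (a) $2t<e$.
- (b) $2t=e$ and $R$ contains a field.
- (c) $2t=e$, $R$ is a complete intersection, and $p>0$ is a nonzerodivisor in $R$.
- (d) $2t=e$, $p>0$, and $(\mathrm W_{e-1})$ holds.

A domain that is a quotient of a regular local ring has $e=d$. By (1.1), Conjecture 1(2) therefore holds in equal characteristic, and for $i<d/2$ in all characteristics. The singularity need not be isolated.

**Theorem B.** Conjecture 1(1) holds in every characteristic.

**Theorem C.** Conjecture 2 holds in every characteristic.

Theorems B and C are unconditional. The only case of Conjecture 1 left conditional is $i=d/2\ge2$ for mixed characteristic rings that are not complete intersections. We do not address the separate semidefiniteness conjecture [DK, Conjecture 3.1(5)]. Section 9 shows that the bound in Theorem A is sharp and gives applications.

### The idea

To construct height pairings, Rössler and Szamuely [RSz, §§3, 5] show that cycle classes come from the cohomology of an intermediate extension. They use alterations and the decomposition theorem, or alternatively weights. The lifting of cycles to intersection cohomology goes back to [BBFGK].

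We apply this idea at a single point. The support condition for an intermediate extension forces the germ of a cycle class of dimension at most $d/2$ to vanish, and a local Chern character sees only that germ. In mixed characteristic we treat the two fibres separately and join them by a weight argument.

## 2. From étale homology to numerical equivalence

Let $B$ be the spectrum of an excellent, strictly henselian regular local ring of dimension $b$ with algebraically closed residue field. Fix a prime $\ell$ invertible on $B$, and put $\Lambda=\overline{\mathbb Q}_\ell$. For $a:X\to B$ quasi-projective, set
$$\omega_X=a^!\Lambda(b)[2b],\qquad H_q(X)=H^{-q}(X,\omega_X).$$
Dimensions of cycles are normalized so that closed points of the closed fibre have dimension zero.

We use the standard formalism of [BBD] and [ILO]. These groups are finite dimensional. The cycle maps $\operatorname{cl}:A_t(X)\to H_{2t}(X)(-t)$ commute with proper pushforward, open restriction, intersection with Cartier divisors, and Chern classes. We also use two vanishing theorems.

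**Artin vanishing** [BBD, §4.1]. For an affine morphism $f$ of varieties, $Rf_*$ is right t-exact and $Rf_!$ is left t-exact for the perverse t-structure.

**Local Lefschetz** (Gabber; see [CS, Theorem 1.1.2]). If $(S,\mathfrak n)$ is a strictly henselian complete intersection in which $\ell$ is invertible, then
$$H^q_{\mathfrak n}(\operatorname{Spec}S,\Lambda)=0\quad\text{for }q<\dim S.\tag{2.1}$$

Let $x$ be a closed point of the closed fibre of $X$. Let $F$ be a bounded complex of vector bundles on $X$, exact away from $x$. Its étale Chern character with supports [Iv], [G] has components
$$\alpha_t(F)\in H^{2t}_x(X,\Lambda(t)).$$
They are additive in $F$ and compatible with pullback. There is a pairing
$$H^{2t}_x(X,\Lambda(t))\times H_{2t}(X)(-t)\longrightarrow H_0(x)=\Lambda,$$
induced by $i_x^!\Lambda\otimes i_x^*\omega_X\to i_x^!\omega_X$. It therefore depends only on the *germ* of the second argument, meaning its image in $H^{-2t}(\omega_X(-t))_x$.

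**Lemma 2.1.** For $t\ge1$ and $z\in A_t(X)$,
$$\operatorname{ch}_t(F)(z)=\langle\alpha_t(F),\operatorname{cl}(z)\rangle.$$
In particular, this number vanishes if $\alpha_t(F)=0$ or if $\operatorname{cl}(z)$ has zero germ at $x$.

*Proof.* We use the splitting principle for complexes, as in [R]. We may assume $z=[V]$ with $V$ integral and $x\in V$.

At the generic point of $V$, choose a complete flag in each kernel $Z_k\subset F_k$. The isomorphisms $F_k/Z_k\cong Z_{k-1}$ extend these to complete flags in the $F_k$. Let $V'$ be the closure of the resulting point in the product of the flag bundles over $V$. Then $V'\to V$ is projective and birational.

On $V'$ the flags filter $F$ by subcomplexes whose quotients are shifts of two-term complexes of line bundles. Away from the fibre over $x$, the maps $F_k/Z_k\to Z_{k-1}$ are isomorphisms preserving complete flags, so these quotients are exact there. Each quotient thus has the form $[M(-D)\to M]$, where $D$ is an effective Cartier divisor lying over $x$.

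In both theories the localized Chern character of this complex is
$$[D]\cdot e^{c_1(M)}\,\frac{1-e^{-c}}{c},\qquad c=c_1(\mathcal O(D)).$$
The lemma follows from additivity, the projection formula and the compatibilities of $\operatorname{cl}$. ∎

## 3. Reduction to schemes of finite type

The following is an approximation argument in the style of Peskine–Szpiro and Hochster.

Let $C$ be a field, or a complete discrete valuation ring with uniformizer $p$. Let $C_0$ be the prime field or $\mathbb Z_p$, respectively. Put $A=C[[y_1,\dots,y_n]]$ and $d=\dim A$. Let $z$ denote the regular system of parameters $(y)$ or $(p,y)$. Let $A'$ be the strict henselization of $C_0[y]$ at $(z)$.

**Lemma 3.1.** Suppose we are given a finite torsion-free $A$-algebra $R$, a bounded complex $F$ of finite free $R$-modules with finite length homology, and an $R$-module $N$ of dimension at most $t$. Then there are data $(R',F',N')$ of the same kind over $A'$ such that
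$$\operatorname{len}_{A'}H_i(F'\otimes_{R'}N')=\operatorname{len}_AH_i(F\otimes_RN)\quad\text{for all }i.$$
If $A\to R$ is flat with complete intersection fibres, the same can be arranged for $A'\to R'$.

*Proof.* The map $C_0[y]\to A$ is regular. By Popescu's theorem [Po], $A$ is a filtered colimit of smooth $C_0[y]$-algebras $A_\lambda$. Since $A_\lambda/(z)\ne0$, Hensel's lemma gives a $C_0[y]$-algebra map $A_\lambda\to A'$.

Any finite diagram of finite $A$-modules and algebras descends to some $A_\lambda$. We denote its base change to $A'$ by a prime. We claim that finitely many given short exact sequences stay exact if $\lambda$ is large.

Suppose an ideal $J\subset A$, with given generators, has height at least $i$, where $i\le d$. We allow the unit ideal. There are $u_1,\dots,u_{d-i}\in(z)$ such that $J+(u)$ contains a power of each $z_j$. These conditions are finitely many equations, and they persist in $A'$. Hence $J'$ also has height at least $i$.

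By the Buchsbaum–Eisenbud criterion [BH, §1.4], a finite free complex over a regular local ring is acyclic exactly when, for each $i$, the minors of the expected size of its $i$th differential generate an ideal of height at least $i$. So a free resolution of length at most $d$ stays acyclic over $A'$. Every short exact sequence is $H_0$ of a degreewise split exact sequence of such resolutions. This proves the claim.

Apply the claim to the short exact sequences describing:

- an embedding of $R$ in a finite free $A$-module;
- the cycles, boundaries and homology of $F$ and of $F\otimes_RN$;
- composition series of these homology modules;
- a composition series of $N/(v_1,\dots,v_t)N$, where $v_j\in(z)$ are chosen to make the length finite.

The composition factors $A/(z)$ become $A'/(z)$, and tensor products commute with base change. This gives torsion-freeness, the equality of lengths and the dimension bound. Finally, flatness with complete intersection fibres descends to some $A_\lambda$ and is stable under base change. ∎

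Now suppose that Theorem A fails. We may complete $R$. In case (c), $R$ is then finite free over some $A=C[[y]]$ of mixed characteristic, with complete intersection fibres.

In the other cases, filter $N$ to assume $N=R/\mathfrak p$ with $\dim N\le t$. Replace $R$ by its quotient by a minimal prime contained in $\mathfrak p$. Then $R$ is a complete domain of dimension $d\ge e$, finite and torsion-free over some $A$.

Apply Lemma 3.1 and descend from $A'$ to an étale neighbourhood. Some point over the origin contributes a nonzero Euler characteristic. Shrinking around it and using (1.1), we obtain the following situation.

**Setting 3.2.** Either $B$ is the spectrum of an algebraically closed field and $d=n$, or $B=\operatorname{Spec}\mathbb Z_p^{\rm sh}$ and $d=n+1$. The scheme $X$ is affine, flat and of finite type over $B$, with fibres of pure dimension $n$. In case (c), it is a local complete intersection. We have $x$ and $F$ as in §2, and an integral closed subscheme $V\ni x$ of dimension $t$, with
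$$1\le t\le d/2,\qquad \operatorname{ch}_t(F)([V])\ne0.$$

Here $t$ may be smaller than before. It is positive because $\operatorname{ch}_0(F)=\sum(-1)^k\operatorname{rank}F_k=0$. Mixed characteristic with $2t=d$ occurs only in cases (c) and (d), and then $d=e$.

The next three sections show that Setting 3.2 cannot occur.

## 4. Cycle classes and the perverse part

This section adapts [RSz, Proposition 5.1]. For a variety $Y$ over a field $k$, write $\omega_{Y/k}$ for its usual dualizing complex.

**Lemma 4.1.** Let $Y$ be quasi-projective of pure dimension $n\ge1$ over a perfect field $k$. Let $\pi:Y'\to Y$ be a disjoint union of projective alterations of the components of $Y$, with $Y'$ smooth [dJ]. Then $R\pi_*\Lambda[n]$ has a perverse direct summand $P$ with these properties.

1. $H^q(P)_y=0$ for $q\ge0$ at every geometric closed point $y$.
2. The trace $R\pi_*\Lambda[n]\to\omega_{Y/k}(-n)[-n]$ factors through the projection to $P$.
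3. A morphism $P\to\omega_{Y/k}(-n)[-n]$ is determined by its restriction to any dense open subset.

Consequently, every class in $H^{-2t}(Y,\omega_{Y/k}(-t))$ pushed forward from $Y'$ comes from $H^{n-2t}(Y,P(n-t))$. This includes the class of every $t$-cycle.

*Proof.* By relative hard Lefschetz and Deligne's splitting criterion, $R\pi_*\Lambda[n]$ is the sum of its shifted perverse cohomology sheaves. These are semisimple over $\bar k$ [BBD, §§5.4, 6.2].

In degree zero, let $P$ be the sum of the geometrically simple summands with $n$-dimensional support. Decomposition by dimension of support is canonical, so it is defined over $k$. Since $\pi$ is generically finite,
$$R\pi_*\Lambda[n]=P\oplus P_1,$$
where $P_1$ vanishes on a dense open subset. The sheaf $P$ is the intermediate extension of a local system placed in degree $-n<0$. The support condition gives (1).

By adjunction and smoothness of $Y'$,
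$$\operatorname{Hom}\bigl(R\pi_*\Lambda[n],\omega_{Y/k}(-n)[-n]\bigr)=H^0(Y',\Lambda).$$
Such a morphism is therefore determined over any dense open subset of $Y$. This proves (3). It also shows that the trace vanishes on $P_1$, which proves (2).

Finally, $\pi$ is proper and surjective, so every rational cycle on $Y$ is a pushforward from $Y'$. ∎

**Corollary 4.2.** If $k$ is algebraically closed and $2t\le n$, every class in the image of $H_{2t}(Y')\to H_{2t}(Y)$ has zero germ at every closed point.

*Proof.* Up to twist, the germ at $y$ comes from $H^{n-2t}(P)_y=0$. ∎

Together with Lemma 2.1, this excludes Setting 3.2 over a field.

## 5. Mixed characteristic below the middle dimension

Let $B=\operatorname{Spec}\mathbb Z_p^{\rm sh}$. Write $\iota:X_s\to X$ and $j:X_\eta\to X$ for the two fibres.

All our data descend to the ring of integers of a finite unramified extension $K/\mathbb Q_p$, which we enlarge when necessary. Geometric Frobenius then acts on the cohomology groups, and it fixes $\operatorname{cl}(V)$ and $\alpha_t(F)$. Write $H^{\rm un}$ for the generalized $1$-eigenspace in $H$. The functor $H\mapsto H^{\rm un}$ is exact. Let $I$ be the inertia group of $K$; it has $\ell$-cohomological dimension one.

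Choose an alteration $X_s'\to X_s$ as in Lemma 4.1.

**Lemma 5.1.** Every class in $H_{2t}(X_s)(-t)^{\rm un}$ is pushed forward from $X_s'$.

*Proof.* Let $Z_a$ be the $(a+1)$-fold fibre product of $X_s'$ over $X_s$. Proper cohomological descent gives
$$E_1^{ab}=H_c^b(Z_a)\Longrightarrow H_c^{a+b}(X_s).$$
By Deligne's theorem, $H_c^b(Z_a)$ has weights at most $b$. So the kernel of $H_c^{2t}(X_s)\to H_c^{2t}(X_s')$ has weights less than $2t$. Dually, the cokernel of $H_{2t}(X_s')(-t)\to H_{2t}(X_s)(-t)$ has positive weights. ∎

**Proposition 5.2.** If $2t<d$, then $\operatorname{cl}(V)$ has zero germ at $x$.

*Proof.* The generic fibre of $V$ is empty or is a variety of dimension $t-1$. Apply Lemma 4.1 to $X_\eta$. Up to twist, the class $j^*\operatorname{cl}(V)$ comes from $H^{n+2-2t}(X_\eta,P)$.

Since $X_\eta$ is affine, the geometric cohomology of $P$ vanishes in positive degrees. The Hochschild–Serre sequence gives $H^q(X_\eta,P)=0$ for $q\ge2$. As $2t\le n$, we conclude that $j^*\operatorname{cl}(V)=0$.

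By localization, $\operatorname{cl}(V)=\iota_*v$ for some $v\in H_{2t}(X_s)(-t)^{\rm un}$. Lemma 5.1 and Corollary 4.2 show that $v$ has zero germ at $x$. Hence so does $\iota_*v$. ∎

This completes the proof of Theorem A(a) and (b).

## 6. The middle dimension in mixed characteristic

Now $2t=d=n+1$. We first transfer weight bounds from global cohomology to nearby cycles.

### 6.1. A Kummer twist

Let $\mathcal A$ be a perverse sheaf on $\mathbb P^r_K$ with support of dimension $n<r$. Its nearby cycles $\Psi$ form a perverse sheaf on $\mathbb P^r_s$ with Galois action. The perverse cohomology sheaves of $\iota^*Rj_*\mathcal A$ are $\Psi^I$ in degree $0$ and $\Psi_I(-1)$ in degree $1$ [I2, §4].

Choose $m>r$ prime to $p$, and assume $\mu_m\subset K$. Given homogeneous coordinates over $\mathcal O_K$, let $H_0,\dots,H_r$ be the coordinate hyperplanes. Let $\kappa:T\to\mathbb P^r$ be the inclusion of their complement, and let $[m]$ be the coordinatewise $m$th power map.

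Fix a rank one summand $L$ of $[m]_*\Lambda|_T$ with nontrivial monodromy around every $H_i$. For example, use the characters $(\xi^{-r},\xi,\dots,\xi)$, with $\xi$ a faithful character of $\mu_m$. On each fibre, $\kappa_!L=R\kappa_*L$, and this sheaf is a summand of $[m]_*\Lambda$.

The next lemma combines generic vanishing, in the spirit of [GL], with the general position argument of Beilinson's basic lemma.

**Lemma 6.1.** The coordinates can be chosen so that a given closed point $x$ lies in $T_s$ and the functor
$$E(G)=H_c^0(T_s,G\otimes L)$$
has the following properties on perverse subquotients of $\Psi$.

1. It is exact, and it takes pure objects of weight $w$ to spaces of weight $w$.
2. $E(G)\ne0$ if $G\ne0$.
3. $E(\Psi)$ is a Galois-equivariant direct summand of $H_c^0(T_{\bar K},\mathcal A\otimes L)$.

The conditions imposed on the coordinates depend only on their reduction modulo $p$.

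*Proof.* Fix a perverse sheaf $G$ on $\mathbb P^r_s$. We claim that for general coordinates,
$$\kappa_!(G|_{T_s}\otimes L)\xrightarrow{\ \sim\ }R\kappa_*(G|_{T_s}\otimes L).\tag{6.1}$$
The analogous statement for $G\boxtimes L$ on $\mathbb P^r_s\times\mathbb P^r_s$ follows from the Künneth formula. Pull it back along the smooth map
$$\mathrm{GL}_{r+1}\times\mathbb P^r_s\to\mathbb P^r_s\times\mathbb P^r_s,\qquad(g,y)\mapsto(y,gy).$$
Deligne's generic base change theorem then gives (6.1) for general $g$.

Impose (6.1) for the finitely many geometrically simple constituents of $\Psi$. It then holds for all subquotients. For these, ordinary and compactly supported cohomology of $G\otimes L$ on $T_s$ agree. By Artin vanishing they are concentrated in degree zero. This gives exactness. Deligne's upper and lower weight bounds give purity, proving (1).

For (2), a tame rank one twist does not change Euler characteristics [I1]. Write $H_J=\bigcap_{i\in J}H_i$. Inclusion–exclusion on the special fibre gives
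$$\dim E(G)=\chi_c(T_s,G)=\sum_{J\subset\{2,\dots,r\}}\chi_c\bigl(H_J\setminus(H_0\cup H_1),\,G[-|J|]\bigr).$$
Choose $H_2,\dots,H_r$ general, so that every $G|_{H_J}[-|J|]$ is perverse, and then choose $H_0,H_1$ general. The preceding argument, applied to a Kummer sheaf ramified along $H_0\cup H_1$, shows that each summand is nonnegative. A summand with $|J|=\dim\operatorname{Supp}G\le r-1$ is positive, since it is the total rank of a nonzero punctual sheaf. Doing this for all simple constituents proves (2).

For (3), note that $L$ is lisse on $T$ over $\mathcal O_K$. Hence the nearby cycles $\Psi'$ of $\mathcal A\otimes\kappa_!L$ restrict to $\Psi\otimes L$ on $T_s$. By (6.1), the composite
$$\kappa_!(\Psi\otimes L)\to\Psi'\to R\kappa_*(\Psi\otimes L)$$
is an isomorphism. Take cohomology and apply proper base change. ∎

### 6.2. Complete intersections

Scholze [S, Theorem 1.14] proved the weight-monodromy conjecture for smooth complete intersections in projective space. We need a consequence for singular ones. The specialization step below follows the idea of Kisin's local constancy theorem [Ki].

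**Lemma 6.2.** Let $Y\subset\mathbb P^r_K$ be any complete intersection of dimension $n\ge1$. Then $H_c^n((Y\cap T)_{\bar K},L)^I$ has weights at most $n$.

*Proof.* Write $Y=V(f_1,\dots,f_{r-n})$. By Bertini, choose forms $g_i$ of the same degrees such that $[m]^{-1}V(g)$ is smooth of dimension $n$. Put $Y_u=V(f+ug)$. On some open neighbourhood $C\subset\mathbb A^1_K$ of $0$, every $Y_u$ has dimension $n$, and $[m]^{-1}Y_u$ is smooth for $u\ne0$.

Let $h$ be the affine morphism to $C$ with fibres $Y_u\cap T$. Its source is a local complete intersection, so $L[n+1]$ is perverse on it by (2.1). Thus $Rh_!L[n+1]\in{}^pD^{\ge0}(C)$. It follows that $\mathcal H=R^nh_!L$ has no nonzero section with finite support. In particular, $\mathcal H_0$ injects into the geometric generic stalk.

For a closed point $u\ne0$, the stalk $\mathcal H_u$ is a summand of the middle cohomology of $[m]^{-1}Y_u$. By Scholze's theorem, its inertia invariants have weights at most $n$, over any finite extension of $K(u)$. We must deduce the same for $u=0$.

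Shrink $C$ so that $\mathcal H$ is lisse away from $0$. Pull back to a finite cover by a smooth curve on which a lattice in this lisse sheaf is residually trivial. Replace $0$ by a point above it, and extend $K$ to make that point rational. This can only enlarge the inertia invariants.

A sufficiently small disc about $0$ gives a morphism
$$\operatorname{Spec}\mathcal O_K[[v]][1/p]\to C$$
that sends $v=0$ to $0$ and sends $v\ne0$ into the locus $u\ne0$. Over $\mathcal O_K[[v]][1/pv]$, the sheaf $\mathcal H$ corresponds to a representation $W$ with pro-$\ell$ image.

Let $\varpi$ be a uniformizer of $K$. By Abhyankar's lemma, the representation factors through an extension
$$1\to J=\mathbb Z_\ell(1)^2\to\Gamma\to\widehat{\mathbb Z}\to1.$$
The two factors of $J$ act on the $\ell$-power roots of $v$ and of $\varpi$, and Frobenius generates the quotient.

The subspace $\mathcal H_0\subset W$ is fixed by the first factor, so $\mathcal H_0^I\subset W^J$. At the point $c$ given by $v=\varpi$, the stalk is $W$ and $I$ acts through $J$. We obtain Frobenius-equivariant inclusions
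$$\mathcal H_0^I\subset W^J\subset\mathcal H_c^I.$$
The last space has weights at most $n$. ∎

**Proof of Theorem A(c).** Embed $X$ as a locally closed subscheme of $\mathbb P^r_{\mathcal O_K}$ with $r>n$. Choose $r-n$ forms of large degree in the ideal of its closure that generate the ideal at $x$ and cut out an $n$-dimensional scheme $Y$ over $K$. The first condition holds on a nonempty $p$-adically open set of tuples, and the second on a nonempty Zariski open set. They can therefore be imposed together.

Take $\mathcal A=\Lambda_Y[n]$, which is perverse by (2.1). Near $x$, its nearby cycles $\Psi$ are those of $X$. By Lemmas 6.1 and 6.2, the space $E(\Psi^I)\subset E(\Psi)^I$ has weights at most $n$.

Consider the triangle
$$\Lambda_{X_s}[n]\to\iota^*Rj_*\Lambda[n]\to\iota^!\Lambda_X[d]\to.$$
Its first term lies in ${}^pD^{\le0}$. Its last term lies in ${}^pD^{\ge0}$, by (2.1) at all points of $X_s$. Near $x$, therefore, $G={}^pH^0(\iota^!\Lambda_X[d])$ is a quotient of $\Psi^I$. Moreover, $H_x^d(X,\Lambda)=H^0(i_x^!G)$ is the largest perverse subobject of $G$ supported at $x$.

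By exactness of $E$, every Frobenius eigenvalue on $H_x^d(X,\Lambda)\otimes L_x$ occurs in $E(\Psi^I)$. Since $L$ has finite order, $H_x^d(X,\Lambda)$ has weights at most $n=2t-1$. The Frobenius-fixed class $\alpha_t(F)\in H_x^d(X,\Lambda(t))$ is therefore zero. By Lemma 2.1, this contradicts Setting 3.2. ∎

### 6.3. The conditional case

**Proof of Theorem A(d).** We show that $\operatorname{cl}(V)$ has zero germ at $x$. For this we may replace $X$ and $V$ by their closures in some $\mathbb P^r_B$ with $r>n$.

Apply Lemma 4.1 to the generic fibre $Y$ over $K$, obtaining $Y'$ and $P$. Take $\mathcal A=P$ in Lemma 6.1. Vary the coordinates within their residue class so that $Y'\to\mathbb P^r_K$ is transverse to all coordinate strata. This is possible by Bertini in characteristic zero. Then
$$Y''=Y'\times_{\mathbb P^r,[m]}\mathbb P^r$$
is smooth and projective, and $E(\Psi)$ is a summand of $H^n(Y''_{\bar K},\Lambda)$.

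By $(\mathrm W_n)$ and Poincaré duality, $E(\Psi)_I$ has weights at least $n$. So does its quotient $E(\Psi_I)$. The sheaf $\Psi$ is mixed, being a summand of the proper direct image of the nearby cycles of the smooth variety $Y'$ (see [HZ]). Lemma 6.1(1) and (2) now give
$$\Psi_I\text{ has weights at least }n.\tag{6.2}$$

Let $\mathcal K=j_{!*}(P[1])$. Explicitly, it is the fibre of $Rj_*P[1]\to\iota_*\Psi_I(-1)$, so
$$\iota^*\mathcal K=\Psi^I[1],\qquad \iota^!\mathcal K=\Psi_I(-1)[-1].$$
Put $D=\omega_X(-d)[-d]$. Since $\iota^!D\in{}^pD^{\ge1}$ and $\iota^*\mathcal K\in{}^pD^{\le-1}$, the trace on $X_\eta$ extends uniquely to a morphism $\varphi:\mathcal K\to D$.

We have $H^0(\mathcal K)_x=H^1(\Psi^I)_x=0$. It therefore suffices to lift $\operatorname{cl}(V)\in H^0(X,D(t))$ to $H^0(X,\mathcal K(t))$.

By Lemma 4.1, its restriction to $X_\eta$ lifts to $H^0(X_\eta,\mathcal K(t))^{\rm un}$. The obstruction to extending this lift lies in $H^0(X_s,\Psi_I(t-1))$. By (6.2), this group has weights at least $n-2t+2=1$, so the obstruction vanishes. After subtracting the image of an extension in $H^0(X,\mathcal K(t))^{\rm un}$, we are left with a class $\iota_*v$, where $v\in H_{2t}(X_s)(-t)^{\rm un}$.

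Let $P_s$ be the sheaf of Lemma 4.1 for $X_s$. By Lemma 5.1, $v$ comes from the cohomology of $P_s$. It remains to factor the trace $P_s\to\omega_{X_s}(-n)[-n]$ through
$$\varphi_s=\iota^!\varphi(1)[1]:\Psi_I\to\omega_{X_s}(-n)[-n].$$

On a small dense open $U\subset X_s$ the target is $\Lambda[n]$, and $\varphi_s$ is surjective. Indeed, at a generic point it is induced by the split surjective trace $\pi_*\Lambda\to\Lambda$, followed by the sum of the residue maps on the branches of $X$.

The lowest weight part $W_n\Psi_I$ still surjects onto $\Lambda[n]$ over $U$. It is pure by (6.2), hence geometrically semisimple [BBD, 5.3.8]. So the trace on $P_s|_U$ lifts to $W_n\Psi_I|_U$, and this lift extends to a morphism $P_s\to W_n\Psi_I$. Its composite with $\varphi_s$ equals the trace over $U$, hence everywhere by Lemma 4.1(3). ∎

This completes the proof of Theorem A.

## 7. Proof of Theorem B

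**Proposition 7.1.** Let $R$ be a quotient of a regular local ring $Q$ by a regular sequence, with $\dim R=d$. Let $N$ have finite projective dimension on the punctured spectrum. Then $\tau_i(N)$ is numerically trivial for $(d+1)/2<i<d$.

*Proof.* Take a flat local extension $Q\to Q'$ such that $Q'$ is complete, has algebraically closed residue field, and has maximal ideal $\mathfrak m_QQ'$. Base change preserves the hypotheses and the numbers $\operatorname{ch}_i(F)(\tau_i(N))$; compare [K1, Lemma 4.1]. So we may apply §2 with $B=\operatorname{Spec}Q$ and $X=\operatorname{Spec}R$.

Let $U=X\setminus\{x\}$. Since $R$ is a complete intersection, $\tau(R)=[X]$. Since $N|_U$ is perfect, the module property of $\tau$ gives
$$\tau_i(N)|_U=\operatorname{ch}_{d-i}(N|_U)\cap[U].\tag{7.1}$$
We have $0<2(d-i)<d-1$, and $X$ is strictly local. By (2.1),
$$H^{2(d-i)}(U,\Lambda)=H_x^{2(d-i)+1}(X,\Lambda)=0.$$
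Thus $\operatorname{cl}(\tau_i(N))$ vanishes on $U$. The restriction $H_{2i}(X)\to H_{2i}(U)$ is injective because $H_{2i}(x)=0$. Now apply Lemma 2.1. ∎

If $R$ has an isolated singularity, the proposition applies to every module, and the classes $\tau_i(N)$ span $A_i(R)$. Hence $\overline A_i(R)=0$ for $(d+1)/2<i<d$.

A local domain either contains a field or has its residue characteristic as a nonzerodivisor. Theorem A(a)–(c) therefore gives $\overline A_i(R)=0$ for $i\le d/2$. This proves Theorem B. ∎

## 8. Proof of Theorem C

Let $R$ be a hypersurface of dimension $d$ with an isolated singularity. Write $X=\operatorname{Spec}R$, with closed point $x$ and punctured spectrum $U$.

Dao and Kurano proved that $\theta$ factors through numerical equivalence when $X$ has a resolution of singularities. We remove that hypothesis using a $K_1$-class, an idea related to [BvS] and [W].

**Proposition 8.1.** For every module $M$ there is a test complex $F$ such that $\theta(M,N)=\chi_F(N)$ for all $N$.

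*Proof.* Replace $M$ by a high even syzygy. A matrix factorization gives exact sequences
$$0\to M'\to R^a\to M\to0,\qquad 0\to M\to R^a\to M'\to0,$$
where $M$ and $M'$ are locally free on $U$. Then
$$\theta(M,N)=\operatorname{len}\operatorname{Tor}_1(M',N)-\operatorname{len}\operatorname{Tor}_1(M,N).$$

Regard both sequences as complexes in degrees $2,1,0$. To the first, add the identity of $M$ in degrees $2,1$ and the identity of $M'$ in degrees $1,0$. Do the same to the second with $M$ and $M'$ exchanged. We obtain two exact differentials on one graded module
$$C=(M\oplus M',\ R^a\oplus M\oplus M',\ M\oplus M').$$
The binary acyclic complex $C|_U$ of vector bundles defines a class $\beta\in K_1(U)$ [Gr].

Tensoring with $N$ maps the localization sequence [TT]
$$K(X\text{ on }x)\to K(X)\to K(U)$$
to the corresponding sequence $G(x)\to G(X)\to G(U)$ for coherent sheaves. Represent $\partial\beta\in K_0(X\text{ on }x)$ by a test complex $F$. Then
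$$\chi_F(N)=\partial(\beta\otimes N)\in G_0(x)=\mathbb Z.$$

The class $\beta\otimes N$ is represented by the restriction to $U$ of the binary complex $C\otimes_RN$. Each of its two differentials has finite length homology, and so defines a point of the homotopy fibre $G(x)$. Both points lie over the point $\sum(-1)^i[C_i\otimes N]$ of $G(X)$. The loop formed by their two null-homotopies over $U$ is $\beta\otimes N$. Its boundary is therefore the difference of the two Euler characteristics, up to a universal sign.

The only homology of the first differential is $\operatorname{Tor}_1(M,N)$, and that of the second is $\operatorname{Tor}_1(M',N)$. Both occur in degree $2$. Hence $\chi_F=\pm\theta(M,-)$, and we shift $F$ if necessary. ∎

Suppose $d\ge2$. Then $R$ is a normal domain. Choose $F$ as in the proposition. Since $\tau(R)=[X]$, we have $\operatorname{ch}_d(F)([X])=\theta(M,R)=0$. By (1.1) and Theorem B,
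$$\theta(M,N)=\begin{cases}0,&d\text{ even},\\ \operatorname{ch}_{(d+1)/2}(F)\bigl(\tau_{(d+1)/2}(N)\bigr),&d\text{ odd}.\end{cases}$$
This proves Conjecture 2(1). Since $\theta$ is symmetric, it also proves (3), and hence (2).

If $N$ is maximal Cohen–Macaulay, it is a vector bundle on $U$. For $i>0$, restriction of $i$-cycles to $U$ is an isomorphism on Chow groups. Thus (7.1) gives $\tau_i(N^*)=(-1)^{d-i}\tau_i(N)$, which proves (4).

If $d=0$, then $[R]$ spans $G_0(R)_{\mathbb Q}$, so $\theta=0$. If $d=1$, then $R$ is reduced, and a rational class is determined by its ranks at the minimal primes. Finite length modules therefore have class zero, and $[M^*]=[M]$. This proves the remaining cases. ∎

## 9. Applications and sharpness

For $M$ of finite projective dimension and $M\otimes N$ of finite length, let
$$\chi(M,N)=\sum_i(-1)^i\operatorname{len}\operatorname{Tor}_i(M,N).$$
Over a regular ring this vanishes when $\dim N<\operatorname{grade}M$. Over singular rings that statement fails [DHM], even when both modules have finite projective dimension [KC]. The following range survives.

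**Corollary 9.1.** Let $R$ be any local ring, and let $M\ne0$ and $N$ be as above, with $g=\operatorname{grade}M\ge1$. Then $\chi(M,N)=0$ if $2\dim N<g$. If $R$ contains a field, it suffices that $2\dim N\le g$.

*Proof.* Complete $R$ and reduce to $N=R/\mathfrak p$. Choose a minimal prime $\mathfrak q\subset\mathfrak p$, and put $S=R/\mathfrak q$ and $h=\dim(M\otimes S)$. For every prime $\mathfrak r$ in the support of $M\otimes S$,
$$g\le\operatorname{depth}R_{\mathfrak r}\le\dim S_{\mathfrak r}.$$
Hence $\dim S-h\ge g$.

Choose $z_1,\dots,z_h\in\mathfrak p$ forming a system of parameters for $M\otimes S$. A finite free resolution of $M$ becomes a test complex over $S/(z)$. Every component of this ring has dimension at least $g$, and $N$ is a module over it. Apply Theorem A. ∎

**Sharpness.** Let $Q$ be any regular local ring with regular system of parameters $x_1,\dots,x_t,y_1,\dots,y_t$. Put
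$$R=Q/\Bigl(\sum x_iy_i\Bigr),\qquad N=Q/(x).$$
Then $\dim R=2t-1$ and $\dim N=t$. By [H], $\theta(Q/(y),N)$ equals the intersection multiplicity of these two modules over $Q$, which is $1$. Proposition 8.1 gives a test complex with $\chi_F(N)=1$.

Over a Cohen–Macaulay ring, the Grothendieck group of test complexes is generated by resolutions of finite length modules [RS, Proposition 2]. So Theorem A fails for $2t=e+1$, and Corollary 9.1 fails for $2\dim N=g+1$. These are the quadric examples of [DHM] and [RS].

**Corollary 9.2.** Let $R$ be Cohen–Macaulay of characteristic $p$ and dimension $d\ge1$. Let $\mathfrak a$ be a proper ideal of finite colength and finite projective dimension. Then there are rational numbers $a_i$ such that
$$\operatorname{len}R/\mathfrak a^{[p^k]}=\sum_{d/2<i\le d}a_ip^{ik}\qquad(k\ge0).$$

*Proof.* Complete $R$, and let $F$ resolve $R/\mathfrak a$. Frobenius pullback preserves finite free resolutions and multiplies $\operatorname{ch}_i(F)$ by $p^i$ [R]. By (1.1), the length is $\sum_i p^{ik}\operatorname{ch}_i(F)(\tau_i(R))$. Theorem A kills the terms with $i\le d/2$. ∎

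Chan and Kurano [CK, Theorem 1.1] realized every pattern of signs of such coefficients with $a_d>0$. Corollary 9.2 shows that their list of patterns is complete.
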